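# The number of orders in a number field of arbitrary degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an asymptotic formula, with explicit exponents, for the number of orders of index at most $X$ in a number field of any degree $n$, and for the number of subrings of $\mathbb Z^n$. The exponents were previously known only for $n\le 5$. For $n\ge7$ the count is asymptotic to $CX^{\gamma_n}$, where $\gamma_n\sim(3-2\sqrt2)n$ is an explicit rational number. We also find the sharp exponent for the number of orders of a given index. In particular, the lower bounds of Brakenhoff and Isham are sharp. The proof uses the Kollár–Shokurov connectedness theorem to reduce to families of orders that are invariant under the symmetric group.

## 1. Introduction

Let $K$ be an étale $\mathbb Q$-algebra of degree $n\ge2$, and let $\mathcal O$ be an order in $K$. The main examples are the ring of integers of a number field and the ring $\mathbb Z^n$. Subrings always contain $1$. Let $a(m)$ be the number of subrings of $\mathcal O$ of index $m$. This function is multiplicative. Put
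$$A(X)=\sum_{m\le X}a(m),\qquad \zeta_{\mathcal O}(s)=\sum_{m\ge1} a(m)m^{-s}=\prod_p\zeta_{\mathcal O,p}(s).$$
For $\mathcal O=\mathcal O_K$, the number of orders of absolute discriminant at most $B$ is $A\big((B/|\operatorname{disc}K|)^{1/2}\big)$. Let $r$ be the number of Galois orbits on the two-element subsets of $\operatorname{Hom}(K,\overline{\mathbb Q})$.

Throughout, $N=n-1$, $q$ is the integer nearest to $\sqrt2\,N$, and
$$d=q-N,\qquad c=c_n=\frac{d(N-d)}{q},\qquad \gamma=\gamma_n=c_n+\frac1q .$$

| $n$ | 2 | 3 | 4 | 5 | 6 | 7 | 8 | 9 | 10 |
|---|---|---|---|---|---|---|---|---|---|
| $q$ | 1 | 3 | 4 | 6 | 7 | 8 | 10 | 11 | 13 |
| $c_n$ | 0 | 1/3 | 1/2 | 2/3 | 6/7 | 1 | 6/5 | 15/11 | 20/13 |
| $\gamma_n$ | 1 | 2/3 | 3/4 | 5/6 | 1 | 9/8 | 13/10 | 16/11 | 21/13 |

Both $c_n$ and $\gamma_n$ equal $(3-2\sqrt2)(n-1)+O(1/n)$.

### Previous results

The general theory of du Sautoy and Grunewald [dSG] gives $A(X)\sim CX^{\alpha}(\log X)^{\beta-1}$ for some $\alpha\in\mathbb Q$ and $\beta\in\mathbb N$, but does not give their values. Explicit computations are due to Datskovsky and Wright [DW] for $n=3$, and to Nakagawa [Na] and Liu [Li] for $n=4$.

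Kaplan, Marcinek and Takloo-Bighash [KMT] proved, for $\mathcal O_K$ and $\mathbb Z^n$, that
$$A(X)\sim CX(\log X)^{r-1}\quad(n\le5),\qquad A(X)\ll X^{n/2-7/6+\varepsilon}\quad (n\ge6).$$
For the individual coefficients $a(m)$ they give the exponents $19/20$ for $n=5$ and $n/2-5/3$ for $n\ge6$, improving on Brakenhoff [Br]. Sulca [Su] proved their conjecture that $\alpha$ is the same for $\mathbb Z^n$ and for all number fields of degree $n$.

In the other direction, Brakenhoff [Br] constructed at least $m^{c_n}$ orders of index $m$ for infinitely many $m$. Building on this, Isham [Is] proved for $\mathbb Z^n$ that $A(X)\gg X^{\gamma_n}$ and that each local factor has abscissa of convergence at least $c_n$. For $\mathbb Z^6$, an observation of Chinta and Takloo-Bighash gives $A(X)\gg X(\log X)^{15}$. (It is recorded in [IK, §3] in the form $X(\log X)^{15}=o(A(X))$. The argument there, a pole of order at least 16, gives the bound as we have stated it.)

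For $n\geq6$, therefore, $\alpha$ was known only to lie between $\gamma_n\approx 0.17n$ and $n/2-7/6$. See [PS] for a 2026 account.

### New results

**Theorem A.** *There are constants $C,\eta>0$, depending on $\mathcal O$, such that as $X\to\infty$:*

1. *if $n\le5$, then $A(X)\sim CX(\log X)^{r-1}$;*
2. *if $n=6$, then $A(X)\sim CX(\log X)^{r}$;*
3. *if $n\ge7$, then $A(X)=CX^{\gamma_n}+O(X^{\gamma_n-\eta})$, where*
$$C=\frac1{q\gamma_n}\prod_p\Big(1-\frac1p\Big)\zeta_{\mathcal O,p}(\gamma_n).$$

Parts 2 and 3 are new, and part 1 recovers the theorem of [KMT]. For $n\ge7$ the order of growth does not depend on the Galois group.

**Theorem B.** *For every $\varepsilon>0$ we have $a(m)\ll_{\mathcal O,\varepsilon}m^{c_n+\varepsilon}$. The exponent is best possible, since $a(m)\ge m^{c_n}$ when $m$ is a $q$-th power. For every prime $p$, the abscissa of convergence of $\zeta_{\mathcal O,p}$ is $c_n$.*

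The upper bounds in Theorem B are new for every $n\ge5$. We do not claim uniformity in $\mathcal O$.

### Method

We bound the dimension of the variety of $\mathbb C[[t]]$-subalgebras of $\mathbb C[[t]]^n$ of given colength. If an irreducible family of subalgebras is stable under $S_n$, its general member has a uniform position property. An argument of Castelnuovo type then bounds the tangent space (§3), and an elementary inequality turns that bound into the constant $c_n$ (§4).

Irreducible components need not be $S_n$-stable. The key step (§5) is that the required inequalities express the log canonicity of an $S_n$-invariant pair. By the connectedness theorem, they need only be checked on $S_n$-stable families. We deduce the dimension bounds in §6 and transfer them to $\mathbb Z_p$ in §7.

Uniform position arguments are due to Castelnuovo and Harris; see [ACGH, Ch. III]. Obtaining invariant divisors from connectedness and tie-breaking is a familiar idea in birational geometry; see for example [Zh].

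## 2. Preliminaries

### The constants

**Lemma 1.** *Let $u\ge0$ be an integer.*

* (a) *$u(N-u)\le c(N+u)$, with equality for $u=d$.*
* (b) *$u(N-u)+1\le\gamma(N+u)$, with equality if and only if $u=d$.*
* (c) *$2d-1<N-c$. If $N\ge6$, then $c\le (N-1)/5$.*
* (d) *$\gamma_n<\gamma_{n+1}$ for $n\ge3$.*

*Proof.* Put $q'=2N^2/q$, so that $c=3N-q-q'$. The definition of $q$ gives $q(q-1)<2N^2\le q(q+1)$. Since $q(q-1)$ is even,
$$q-1<q'-1/q<q'\le q+1 .$$
With $\delta=N+u$ we have
$$c\delta-u(N-u)=(\delta-q)(\delta-q'),\qquad \gamma\delta-u(N-u)-1=(\delta-q)(\delta-q'+1/q).$$
This proves (a) and (b).

Next, $N-c=q+q'-2N>2d-1$. Also $q+q'\ge2\sqrt2N$, so $c<0.172N$, which is at most $(N-1)/5$ for $N\ge8$. The table covers $N=6,7$. This proves (c).

For $n\ge3$ we have $d\ge1$, and hence $\gamma_n=\frac{d(N-d)+1}{N+d}<d$. Applying (b) in degree $n+1$ gives
$$\gamma_{n+1}\ge\frac{d(N-d)+1+d}{N+d+1}>\gamma_n. \qquad\square$$

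### Orders over $\mathbb C[[t]]$

Let $\mathfrak o=\mathbb C[[t]]$ and $\Lambda=\mathfrak o^n$, with coordinates indexed by $0,\dots,N$. In §§2–6, an *order* is an $\mathfrak o$-subalgebra $R\subset\Lambda$ of finite colength $\delta(R)=\dim_{\mathbb C}\Lambda/R$. Its *cotype* $\mathbf e=(e_1\le\dots\le e_N)$ is defined by
$$\Lambda/R\cong\bigoplus_{i=1}^N\mathfrak o/t^{e_i}.$$
Thus $\delta(R)=|\mathbf e|=\sum e_i$.

The orders of colength $\delta$ form a closed subvariety $M_\delta$ of a Grassmannian of subspaces of $\Lambda/t^\delta\Lambda$. Those of cotype $\mathbf e$ form a locally closed subset $M_{\mathbf e}$.

For a nonempty set $S$ of coordinates, let $R_S\subset\mathfrak o^S$ be the projection of $R$, and let $\delta(R_S)$ be its colength. For $1\le i\le N$ put
$$\bar\delta_i(R)=\binom n{i+1}^{-1}\sum_{|S|=i+1}\delta(R_S).$$
In particular $\bar\delta_N=\delta$.

A *family* is an irreducible closed subvariety $Z$ of some $M_\delta$. The invariants $\mathbf e$, $\delta(R_S)$ and $\bar\delta_i$ are constant on a dense open subset of $Z$, and we call these values the invariants of $Z$. The family is *symmetric* if it is stable under the action of $S_n$ on the coordinates. Its individual members need not be stable.

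**Lemma 2.** *Let $R$ have cotype $\mathbf e$. After a permutation of the coordinates, $\Lambda$ has a basis $1,y_1,\dots,y_N$ such that*

* *$y_j$ vanishes in coordinates $0,\dots,j-1$ and equals $1$ in coordinate $j$;*
* *$1,t^{e_1}y_1,\dots,t^{e_N}y_N$ is a basis of $R$.*

*Proof.* Let $\Lambda'$ consist of the elements with zeroth coordinate $0$. Then $R=\mathfrak o\oplus(R\cap\Lambda')$. Choose a basis $y_i$ of $\Lambda'$ such that the $t^{e_i}y_i$ form a basis of $R\cap\Lambda'$. This property is preserved by scaling $y_i$ by a unit, and by adding multiples of $y_i$ to $y_j$ for $j>i$.

Some coordinate of $y_1$ is a unit. Call it coordinate $1$, scale it to $1$, and clear it from $y_2,\dots,y_N$. Continue with $y_2$, and so on. $\square$

For $l\ge0$, let $V_l\subset\mathbb C^n$ be the reduction of $t^{-l}R\cap\Lambda$ modulo $t$. Then
$$1\in V_0\subset V_1\subset\cdots,\qquad V_lV_m\subset V_{l+m},\qquad \dim V_l=1+\#\{i:e_i\le l\}.$$

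Call $R$ *local* if $e_1\ge1$, that is, if $R\subset\mathfrak o+t\Lambda$. If $R$ is not local, the algebra $V_0$ contains a nontrivial idempotent. This lifts to $R$, because $R$ is complete. So $R=R'\times R''$ for some partition of the coordinates into two nonempty sets.

Every $\mathfrak o$-module between $\mathfrak o+t^2\Lambda$ and $\mathfrak o+t\Lambda$ is an order; this is Brakenhoff's construction. Hence, for
$$\mathbf e^{(u)}=(\underbrace{1,\dots,1}_{N-u},\underbrace{2,\dots,2}_{u}),$$
the variety $M_{\mathbf e^{(u)}}$ is a Grassmannian of dimension $u(N-u)$.

## 3. Symmetric families

Write $z_+=\max(z,0)$. For a cotype $\mathbf e$ put
$$f_i=e_{\lfloor (i+1)/2\rfloor}+e_{\lceil (i+1)/2\rceil}\quad(1\le i\le N),\qquad 
\Phi(\mathbf e)=\sum_{i,j=1}^N\big[(e_j-e_i)_+-(e_j-f_i)_+\big].$$

**Proposition 3.** *A symmetric family $Z$ of cotype $\mathbf e$ satisfies*
$$\bar\delta_i=e_1+\dots+e_i\quad(1\le i\le N),\qquad \dim Z\le\Phi(\mathbf e).$$

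*Proof.* By symmetry, the generic value of $\delta(R_S)$ depends only on $|S|$. By Lemma 2, it equals $e_1+\dots+e_i$ for some $S$ of size $i+1$. This proves the first assertion.

*Step 1: uniform position.* For each $l$, some Plücker coordinate of $V_l$ is generically nonzero on $Z$. By symmetry, all of them are. So a general $R\in Z$ has the following property:

> **(U)** For every $l$ and every $S$ with $|S|\le\dim V_l$, the projection $V_l\to\mathbb C^S$ is surjective.

Fix a smooth point $R$ of $Z$ that satisfies (U) and near which the cotype is constant.

*Step 2: the tangent space.* Let $T$ be the tangent space of $Z$ at $R$. A vector in $T$ is represented by a holomorphic curve $R_z$ in $Z$ with $R_0=R$. It is identified with the linear map
$$D:R\to\Lambda/R,\qquad D(x_0)=\tfrac{d}{dz}x_z\big|_{z=0}\bmod R,$$
where $x_z\in R_z$ is any holomorphic section, taken modulo $t^\delta\Lambda$.

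Since each $R_z$ is an $\mathfrak o$-algebra, $D$ is an $\mathfrak o$-linear derivation. Since the cotype is constant, the spaces $R_z\cap t^l\Lambda$ have constant codimension. Each $x_0\in R\cap t^l\Lambda$ therefore extends to a section lying in $t^l\Lambda$, and so
$$D(R\cap t^l\Lambda)\subset t^l(\Lambda/R)\qquad(l\ge0).\tag{1}$$

Use Lemma 2 to write $\Lambda/R=\bigoplus_i(\mathfrak o/t^{e_i})y_i$. The subspace $\Lambda_j=\bigoplus_{i\ge j}(\mathfrak o/t^{e_i})y_i$ is the image of an ideal of $\Lambda$, so it is an $R$-submodule. The ring $R$ acts on $\Lambda_j/\Lambda_{j+1}=\mathfrak o/t^{e_j}$ through coordinate $j$.

Let $T_j$ be the space of $\mathfrak o$-linear derivations from $R$ to this module that vanish on $R\cap t^{e_j}\Lambda$. If $D\in T$ takes values in $\Lambda_j$, then its $y_j$-component lies in $T_j$, by (1). Filtering $T$ accordingly gives
$$\dim Z=\dim T\le\sum_{j=1}^N\dim T_j.\tag{2}$$

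*Step 3: a filtration of $T_j$.* Fix $j$, and let $T_j^{l}$ consist of the $D\in T_j$ that vanish on $R\cap t^l\Lambda$. Thus
$$0=T_j^0\subset T_j^1\subset\dots\subset T_j^{e_j}=T_j.$$
Let $l<e_j$. An element $D\in T_j^{l+1}$ maps $R\cap t^l\Lambda$ into the one-dimensional subspace of $\mathfrak o/t^{e_j}$ killed by $t$. It therefore induces a linear functional on
$$(R\cap t^l\Lambda)/(R\cap t^{l+1}\Lambda)\cong V_l.$$
This embeds $T_j^{l+1}/T_j^l$ in $V_l^*$.

These functionals kill $1$, because $D(t^l)=0$. They also kill $vw$ whenever
$$v\in V_{l'},\qquad w\in V_{l''},\qquad l'+l''\le l,\qquad v_j=w_j=0.\tag{3}$$
To see this, represent $v$ and $w$ by $x\in R\cap t^{l'}\Lambda$ and $x'\in R\cap t^{l''}\Lambda$. Subtracting the scalars $x_j\in t^{l'+1}\mathfrak o$ and $x'_j\in t^{l''+1}\mathfrak o$, we may assume that $x_j=x'_j=0$. The Leibniz rule then gives $D(t^{l-l'-l''}xx')=0$.

*Step 4: counting products.* Suppose $f_i\le l$. Put $i'=\lfloor(i+1)/2\rfloor$ and $i''=\lceil(i+1)/2\rceil$, so that $i'+i''=i+1$. Choose a set $S$ of $i$ coordinates, none equal to $j$.

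For $k\in S$, split $S\setminus\{k\}$ into sets $S'$ and $S''$ of sizes $i'-1$ and $i''-1$. Since $\dim V_{e_{i'}}\ge i'+1$, property (U) gives $v\in V_{e_{i'}}$ that equals $1$ at $k$ and vanishes on $S'\cup\{j\}$. Likewise there is $w\in V_{e_{i''}}$ that equals $1$ at $k$ and vanishes on $S''\cup\{j\}$. The pair $v,w$ satisfies (3), and $vw$ restricts to the $k$-th standard basis vector of $\mathbb C^S$.

So the products in (3) span a space of dimension at least $i$. This space does not contain $1$, since its elements vanish at $j$. As $f_i$ is nondecreasing in $i$, we conclude that
$$\dim T_j^{l+1}/T_j^l\le\#\{i:e_i\le l\}-\#\{i:f_i\le l\}.$$
Summing over $0\le l<e_j$ gives
$$\dim T_j\le\sum_i\big[(e_j-e_i)_+-(e_j-f_i)_+\big].$$
Now apply (2). $\square$

## 4. An inequality for $\Phi$

Let $c\le\lambda\le N$ and put $L=N-\lambda$. For integers $k,m\geq0$ define
$$B_k=\sum_{v=0}^{k-1}(L-2v-1)_+,\qquad Q_m=\sum_{y\ge2m}(L-y)_+,$$
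where $v$ and $y$ run over integers. Put
$$B(\lambda)=B_N=\max_{u\in\mathbb Z_{\ge0}}u(L-u).$$
This function of $\lambda$ is nonincreasing, and $B(c)=cN$ by Lemma 1(a). Finally, for $1\le m\le N-1$ put
$$s_m(\lambda)=(\lambda-m)(N-m)+B_{N-m}-Q_m .$$

**Proposition 4.** *For $0\le e_1\le\dots\le e_N$ and $c\le\lambda\le N$,*
$$\Phi(\mathbf e)\le\lambda|\mathbf e|-\big(\lambda N-B(\lambda)\big)e_1-\sum_{m=1}^{N-1}s_m(\lambda)(e_{m+1}-e_m).\tag{4}$$
*Every $s_m(\lambda)$ is nonnegative, and $s_m(\lambda)>0$ if $\lambda>c$ and $2m<N-c$. In particular, $\Phi(\mathbf e)\le c|\mathbf e|$.*

*Proof.* Put $\Delta_m=e_{m+1}-e_m$. Then
$$|\mathbf e|=Ne_1+\sum_m(N-m)\Delta_m,\qquad \sum_{i,j}(e_j-e_i)_+=\sum_m m(N-m)\Delta_m,$$
and
$$e_j-f_i=-e_1+\sum_{m<j}\Delta_m-\sum_{2m\le i}\Delta_m-\sum_{2m+1\le i}\Delta_m .$$
For $1\le i,j\le N$ introduce the weights
$$w_{ij}=\min\{1,\,(L-2(N-j)-i)_+\}\in[0,1].$$
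Since $L\le N$, we have $\sum_{i\ge i_0}w_{ij}=(L-2(N-j)-i_0)_+$ for every $i_0\ge1$. Therefore
$$\sum_{i,j}(e_j-f_i)_+\ \ge\ \sum_{i,j}w_{ij}(e_j-f_i)\ =\ -B(\lambda)e_1+\sum_m(B_{N-m}-Q_m)\Delta_m .$$
These formulas give (4).

The function $(\lambda-m)(N-m)+B_{N-m}$ is nondecreasing in $\lambda$, because $B_{N-m}$ is a sum of $N-m$ terms of slope at least $-1$. The function $-Q_m$ is nondecreasing in $\lambda$, and it is strictly increasing while $L>2m$. It therefore remains to prove that $s_m(c)\ge0$. From now on let $\lambda=c$.

If $2m\ge L$, then $Q_m=0$ and
$$B_{N-m}\ge\sum_{v=0}^{N-m-1}(L-2v-1)=(N-m)(m-c).$$
Hence $s_m(c)\ge0$.

Now suppose $2m<L$. Then $N-m>L/2$, so $B_{N-m}=B(c)=cN$. Also $Q_m=Q_0-2mL+m(2m-1)$, and
$$Q_0=2B(c)+\sum_{v\ge0}\min\{1,(L-2v)_+\}\le 2cN+\frac{L+1}2 .$$
With $\tau=N-3c$, it follows that
$$s_m(c)\ge m(\tau+1-m)-\frac{L+1}2=(m-1)(\tau-m)+\Big(\tau-\frac{L+1}2\Big).$$
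If $N\ge6$, Lemma 1(c) gives $\tau\ge(L+1)/2>m$, so both terms are nonnegative.

If $N\le5$, the only pairs with $2m<L$ are $(N,m)=(3,1),(4,1),(5,1),(5,2)$. The definition gives $s_m(c)=0,\ 0,\ 2/7,\ 5/7$ respectively. $\square$

## 5. Reduction to symmetric families

**Proposition 5.** *Let $\lambda<n$ and $\mu_1,\dots,\mu_N\ge0$ be real numbers. Suppose that*
$$\dim Z\le\lambda\delta-\sum_{i=1}^N\mu_i\bar\delta_i\tag{5}$$
*holds for all symmetric families, of all colengths. Then it holds for all families.*

We first translate the statement into the language of arcs.

### Orders and arcs

Let $\mathbb A=(\mathbb C^n)^n$ be the space of $n$-tuples $x=(x_1,\dots,x_n)$ of elements of the algebra $\mathbb C^n$. The group $S_n$ acts on $\mathbb A$ through its action on this algebra. Let $P(x)$ be the matrix with $n$ rows whose columns are the monomials $x_1^{b_1}\cdots x_n^{b_n}$ with $0\le b_k<n$. We use the following homogeneous ideals:

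* $\mathfrak a_i$ is generated by the minors of $P$ of size $i+1$;
* $J=\mathfrak a_N$;
* $J_S$ is generated by the maximal minors of the rows indexed by $S$.

The zero locus $V(J)$ consists of the tuples that fail to separate some two coordinates. It has codimension $n\ge2$, and it contains the zero loci of all the $\mathfrak a_i$ and $J_S$.

An arc in $\mathbb A$ is a tuple $x\in\Lambda^n$. By the Cayley–Hamilton theorem, the columns of $P(x)$ span $R(x)=\mathfrak o[x_1,\dots,x_n]$. So $R(x)$ is an order exactly when $\operatorname{ord}_xJ<\infty$, and then
$$\operatorname{ord}_x\mathfrak a_i=e_1+\dots+e_i,\qquad \operatorname{ord}_xJ_S=\delta(R(x)_S).\tag{6}$$

A *cylinder* is the inverse image of a constructible subset of some jet space $(\Lambda/t^k\Lambda)^n$. Its codimension is the codimension of that subset.

**Lemma 6.** *If $Z\subset M_\delta$ is nonempty and constructible, then $\widetilde Z=\{x:R(x)\in Z\}$ is a cylinder of codimension $n\delta-\dim Z$.*

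*Proof.* The condition $\operatorname{ord}_xJ=\delta$ defines a locally closed subvariety $W$ of $(\Lambda/t^{\delta+1}\Lambda)^n$. For such $x$ we have $R(x)\supset t^\delta\Lambda$. Moreover, $R(x)/t^\delta\Lambda$ is the image of a linear map that depends polynomially on $x\in W$ and has constant rank. Hence $x\mapsto R(x)$ is a morphism $W\to M_\delta$.

Its fibre over $R$ is a nonempty open subset of $(R/t^{\delta+1}\Lambda)^n$, which has codimension $n\delta$ in the jet space. $\square$

Let $\pi:Y\to\mathbb A$ be a log resolution of $J$ that is an isomorphism outside $V(J)$. Write
$$J\mathcal O_Y=\mathcal O_Y\Big(-\sum_{j=1}^hm_jE_j\Big),\qquad K_{Y/\mathbb A}=\sum_{j=1}^h(k_j-1)E_j,$$
with prime divisors $E_j$ and integers $m_j\ge1$. Every $E_j$ is exceptional, because $V(J)$ has codimension at least $2$.

An arc with $\operatorname{ord}_x J<\infty$ lifts uniquely to $Y$. For $\nu\in\mathbb Z_{\ge0}^h$, let $C_\nu$ be the set of arcs whose lift has contact order $\nu_j$ with $E_j$ for every $j$. We use two published theorems.

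**Contact loci** ([ELM, Theorem A]). *If $\bigcap_{\nu_j>0}E_j\neq\emptyset$, then $C_\nu$ is a nonempty cylinder of codimension $\sum_j\nu_jk_j$.* Otherwise $C_\nu$ is empty.

**Kollár–Shokurov connectedness** ([KM, Theorem 5.48]). *Let $\pi$ be a proper birational morphism from a smooth complex variety $Y$ to a normal variety. Let $\Gamma$ be a $\mathbb Q$-divisor on $Y$ with simple normal crossing support, such that $\pi_*\Gamma$ is effective and $-(K_Y+\Gamma)$ is $\pi$-nef. Then the union of the components of $\Gamma$ with coefficient at least $1$ is connected in a neighbourhood of every fibre of $\pi$.*

### Proof of Proposition 5

Put $\psi=(n-\lambda)\delta+\sum_i\mu_i\bar\delta_i$. Then (5) reads $n\delta-\dim Z\ge\psi$.

*Step 1: an equivariant resolution.* Let $\mathfrak b_i=\prod_{|S|=i+1}J_S$. These ideals are invariant under $S_n$ and under scaling by $\mathbb C^\times$, and $\mathfrak b_N=J$.

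Take $\pi$ to be the functorial principalization of $\prod_i\mathfrak b_i$ [Ko, Theorem 3.35]. It is a log resolution, and it is an isomorphism outside $V(J)$. It is a composition of blow-ups whose centres are smooth and, by functoriality, invariant under $S_n\times\mathbb C^\times$. It has two further properties.

* (i) *Distinct $E_j$ in the same $S_n$-orbit are disjoint.* They are strict transforms of distinct components of the smooth exceptional divisor of a single blow-up.
* (ii) *Every $E_j$ meets $\pi^{-1}(0)$.* The divisible group $\mathbb C^\times$ acts trivially on the finite set of the $E_j$. So $\pi(E_j)$ is a closed cone, and it contains $0$.

Write $\mathfrak b_i\mathcal O_Y=\mathcal O_Y(-G_i)$, and put
$$F=(n-\lambda)G_N+\sum_i\mu_i\binom n{i+1}^{-1}G_i=\sum_jF_jE_j .$$
The divisor $F$ is $S_n$-invariant, and every $F_j$ is positive. Each $\mathcal O_Y(-G_i)$ is generated by global sections, so $-F$ is $\pi$-nef. By (6),
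$$\psi(R(x))=\sum_j\nu_jF_j\qquad\text{for }x\in C_\nu.\tag{7}$$

*Step 2: if $E_j$ is $S_n$-stable, then $k_j\ge F_j$.* Let $\nu$ be the $j$-th unit vector. The set $C_\nu$ is $S_n$-stable. It is also irreducible, being the image of the irreducible set of arcs on $Y$ that meet $E_j$ transversally at a point on no other $E_i$.

The closure $Z$ of $\{R(x):x\in C_\nu\}$ in $M_{m_j}$ is therefore a symmetric family. By (7), it has $\psi=F_j$. Since $C_\nu\subset\widetilde Z$, Lemma 6 and the hypothesis give
$$k_j=\operatorname{codim}C_\nu\ge nm_j-\dim Z\ge F_j .$$

*Step 3: $k_j\ge F_j$ for every $j$.* Suppose instead that $\min_jk_j/F_j<1$.

The morphism $\pi$ is projective, and $\operatorname{Pic}Y$ is generated by the $E_j$. Averaging over $S_n$ therefore gives an invariant $\pi$-ample combination of the $E_j$. Consequently, in the space of invariant real divisors $D=\sum D_jE_j$, those with $-D$ $\pi$-ample form an open set whose closure contains $F$.

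Choose a rational point $D$ of this open set such that the ratios $k_j/D_j$ take different values on different orbits. Choose it so close to $F$ that every $D_j$ is positive and every index minimizing $k_j/D_j$ satisfies $k_j<F_j$. Put $\theta=\min_jk_j/D_j$ and
$$\Gamma=\theta D-K_{Y/\mathbb A}=\sum_j(\theta D_j-k_j+1)E_j .$$
All coefficients of $\Gamma$ are at most $1$, and those equal to $1$ belong to exactly one orbit. Moreover $\pi_*\Gamma=0$, and $-(K_Y+\Gamma)\sim_{\mathbb Q}-\theta D$ is $\pi$-ample.

By the connectedness theorem, the union of the divisors in this orbit is connected near $\pi^{-1}(0)$. By (i) and (ii), the orbit consists of a single divisor $E_j$. This divisor is $S_n$-stable and satisfies $k_j<F_j$, which contradicts Step 2.

*Step 4: conclusion.* Let $Z$ be any family, and let $Z^\circ$ be a dense open subset on which $\psi$ is constant. Only finitely many $C_\nu$ meet $\widetilde{Z^\circ}$, since they must satisfy $\sum\nu_jm_j=\delta$. They cover $\widetilde{Z^\circ}$. By Step 3 and (7), each has codimension
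$$\sum_j\nu_jk_j\ge\sum_j\nu_jF_j=\psi.$$
Lemma 6 now gives $n\delta-\dim Z\ge\psi$. $\square$

## 6. The dimension theorem

Put $\alpha_n=\max(1,\gamma_n)$. By the table and Lemma 1(d), we have $\alpha_n=1$ for $n\le6$ and $\alpha_n>\alpha_{n-1}$ for $n\ge7$. Call a cotype $\mathbf e$ *critical* if either

* $n\le6$ and $|\mathbf e|=1$, or
* $n\ge6$ and $\mathbf e=\mathbf e^{(d)}$.

**Theorem 7.** *Let $Z$ be a family of colength $\delta\ge1$ and cotype $\mathbf e$.*

* (a) *$\dim Z\le c_n\delta$.*
* (b) *If $e_1\ge1$ and $\delta=N+u$ with $0\le u\le d$, then $\dim Z\le u(N-u)$. The inequality is strict unless $\mathbf e=\mathbf e^{(u)}$.*
* (c) *$\dim Z+1\le\alpha_n\delta$. The inequality is strict unless $\mathbf e$ is critical.*

*Proof.* (a) This holds for symmetric families by Propositions 3 and 4, and hence for all families by Proposition 5.

(b) If $\mathbf e=\mathbf e^{(u)}$, the bound was noted in §2. So suppose $\mathbf e\ne\mathbf e^{(u)}$. Then $e_N\ge3$ and $u\ge2$.

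Take $\lambda=N-2u+1$. Lemma 1(c) gives $\lambda>c$. We have $B(\lambda)=u(u-1)$, and $\kappa=\lambda N-B(\lambda)$ is positive because $B(\lambda)\le B(c)=cN$. By Lemma 1(c) and Proposition 4, $s_m(\lambda)>0$ for $m\le u-1$. Choose $\varepsilon>0$ such that $\varepsilon u$ is smaller than $\kappa$ and than each of these $s_m(\lambda)$.

On any symmetric family, Proposition 3 gives
$$\bar\delta_1=e_1,\qquad \bar\delta_u-u\bar\delta_1=\sum_{m=1}^{u-1}(u-m)(e_{m+1}-e_m).$$
Propositions 3 and 4 therefore show that all symmetric families satisfy
$$\dim\le\lambda\delta-(\kappa-\varepsilon u)\bar\delta_1-\varepsilon\bar\delta_u .\tag{8}$$
By Proposition 5, inequality (8) also holds for $Z$.

Let $R$ be a general member of $Z$. It is local, so $R_S\subset\mathfrak o+t\mathfrak o^S$ and $\delta(R_S)\ge|S|-1$ for all $S$. Thus $\bar\delta_1\ge1$ and $\bar\delta_u\ge u$.

We claim that $\bar\delta_u>u$. Otherwise $R_S=\mathfrak o+t\mathfrak o^S$ for every $S$ of size $u+1$. An element of $R$ with one coordinate divisible by $t$ lies in $t\Lambda$. It follows that $V_1\to\mathbb C^S$ is surjective whenever $|S|\le u+1$.

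Fix a coordinate $k$. Since $1\in V_1$, there is a set $U\ni k$ for which $V_1\to\mathbb C^U$ is an isomorphism. The complement of $U$ has $\#\{i:e_i\ge2\}\le u$ elements. So there are $v,w\in V_1$ with $v_k=w_k=1$, where $v$ vanishes on $U\setminus\{k\}$ and $w$ vanishes outside $U$. Their product is the $k$-th standard basis vector. As $k$ was arbitrary, $V_2=\mathbb C^n$. This contradicts $e_N\ge3$ and proves the claim.

Now (8) gives
$$\dim Z<\lambda(N+u)-\kappa=\lambda u+u(u-1)=u(N-u).$$

(c) First suppose that $e_1\ge1$. If $\delta>q$, then (a) gives $\dim Z+1\le c\delta+1<\gamma\delta$. If $\delta\le q$, then (b) and Lemma 1(b) give $\dim Z+1\le\gamma\delta$, with equality only when $\mathbf e=\mathbf e^{(d)}$. That cotype is critical for $n=2$ and for $n\ge6$, while $\gamma<\alpha_n$ for $3\le n\le5$. This settles the local case, which is the only case when $n=2$.

Now suppose that $e_1=0$, and use induction on $n$. The general member of $Z$ is a product. Since $Z$ is irreducible, $Z\subset Z'\times Z''$ for families of ranks $n',n''<n$ and colengths $\delta',\delta''$ with $\delta'+\delta''=\delta$.

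If both colengths are positive, then $\dim Z+2\le\alpha_{n-1}\delta\le\alpha_n\delta$. Otherwise, say $\delta''=0$. Then
$$\dim Z+1\le\dim Z'+1\le\alpha_{n'}\delta\le\alpha_n\delta.$$
Equality throughout forces $n\le6$. It also forces $Z'$ to have critical cotype in rank $n'\le5$, so that $\delta=1$. Hence $\mathbf e$ is critical. $\square$

## 7. From $\mathbb C[[t]]$ to $\mathbb Z_p$

We return to the order $\mathcal O$. Let $a_{\mathbf e}(p)$ be the number of subrings $R$ of $\mathcal O_p=\mathcal O\otimes\mathbb Z_p$ with $\mathcal O_p/R\cong\bigoplus_{i=1}^N\mathbb Z/p^{e_i}$. Then $a(p^\delta)=\sum_{|\mathbf e|=\delta}a_{\mathbf e}(p)$. The next proposition uses the standard method of Igusa and Denef [De].

**Proposition 8.**

* (a) *There are constants $C_0,h$ such that, for all but finitely many $p$ and all $\mathbf e$,*
$$a_{\mathbf e}(p)\le C_0(1+|\mathbf e|)^h\,p^{\dim M_{\mathbf e}}.$$
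*The right side is read as $0$ if $M_{\mathbf e}$ is empty.*
* (b) *For every $p$, the series $\zeta_{\mathcal O,p}(s)$ converges for $\operatorname{Re}s>c$.*

*Proof.* Choose a $\mathbb Z$-basis of $\mathcal O$. It identifies $n$-tuples of elements of $\mathcal O$ with integral points of affine $n^2$-space. Define $P(x)$, $\mathfrak a_i$ and $J$ over $\mathbb Z$ as in §5, writing the monomials in this basis. For $x\in\mathcal O_p^{\,n}$ outside $V(J)$, the cotype of $\mathbb Z_p[x]$ satisfies
$$v_p(\mathfrak a_i(x))=e_1+\dots+e_i.$$
An isomorphism $\mathcal O\otimes\mathbb C\cong\mathbb C^n$ identifies these ideals with those of §5, because it multiplies $P$ on the left by an invertible constant matrix.

Give $\mathcal O_p^{\,n}$ Haar measure $1$. If $R$ is a subring of index $p^\delta$, the tuples that form a $\mathbb Z_p$-basis of $R$ have measure
$$p^{-n\delta}\prod_{i=1}^n(1-p^{-i})\ge\tfrac14p^{-n\delta}.$$
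All of them satisfy $\mathbb Z_p[x]=R$. Hence
$$a_{\mathbf e}(p)\le4p^{n|\mathbf e|}\operatorname{vol}\{x:\mathbb Z_p[x]\text{ has cotype }\mathbf e\}.\tag{9}$$

Take a log resolution $\pi:Y\to\mathbb A^{n^2}_{\mathbb Q}$ of $\prod_i\mathfrak a_i$ that is an isomorphism outside $V(J)$. Let $E_1,\dots,E_h$ be the smooth $\mathbb Q$-irreducible components of $\pi^{-1}V(J)$, with $m_j$ and $k_j$ as before.

Suppose that $E_\nu=\bigcap_{\nu_j>0}E_j$ is nonempty; here $E_\nu=Y$ for $\nu=0$. Then $\nu$ determines a cotype $\mathbf e(\nu)$ by
$$e_1+\dots+e_i=\sum_j\nu_j\operatorname{ord}_{E_j}\mathfrak a_i .$$
Apply the contact locus theorem to the geometric components of the $E_j$. It shows that the complex arcs with contact orders $\nu$ form a nonempty cylinder of codimension $\sum\nu_jk_j$. By (6), this cylinder lies in $\widetilde{M_{\mathbf e(\nu)}}$. Lemma 6 therefore gives
$$\sum_j\nu_jk_j\ge n|\mathbf e(\nu)|-\dim M_{\mathbf e(\nu)}.\tag{10}$$

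(a) For all but finitely many $p$, the resolution has good reduction. That is, $\pi$ extends to a proper morphism of smooth $\mathbb Z_p$-schemes, $\sum E_j$ has relative simple normal crossings, and the monomial expressions for the $\mathfrak a_i$ and for the Jacobian remain valid.

For such $p$, consider the $x\in\mathbb Z_p^{n^2}$ whose lift to $Y(\mathbb Z_p)$ has contact orders $\nu$. Let $b=\#\{j:\nu_j>0\}$. By the change of variables formula, each residue disc of $Y$ containing such a lift contributes measure
$$(p-1)^b\,p^{-n^2}\,p^{-\sum\nu_jk_j}.$$
The number of these discs is at most $\#E_\nu(\mathbb F_p)=O(p^{n^2-b})$. The total measure is thus $O(p^{-\sum\nu_jk_j})$, uniformly in $p$ and $\nu$.

Since $\sum m_j\nu_j=|\mathbf e(\nu)|$ and every $m_j\ge1$, at most $(1+|\mathbf e|)^h$ vectors $\nu$ have $\mathbf e(\nu)=\mathbf e$. Now (9) and (10) prove (a).

(b) Take $\nu$ to be a unit vector in (10). Theorem 7(a) then gives $k_j\ge(n-c)m_j$. For any prime $p$ and real $s$, inequality (9) gives
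$$\zeta_{\mathcal O,p}(s)\le4\int_{\mathbb Z_p^{n^2}}|J(x)|_p^{\,s-n}\,dx .$$
Pull this integral back to the compact $p$-adic manifold $\pi^{-1}(\mathbb Z_p^{n^2})$. In suitable local coordinates $z_j$, the integrand is a bounded function times
$$\prod_j|z_j|_p^{\,k_j-1+(s-n)m_j}.$$
If $s>c$, every exponent exceeds $-1$, so the integral is finite. $\square$

## 8. Proofs of the main theorems

### Proof of Theorem B

By Theorem 7(a) and Proposition 8(a), for all but finitely many $p$ and all $\delta$,
$$a(p^\delta)\le C_0(1+\delta)^{h+N}p^{c\delta}.\tag{11}$$
For each remaining prime, Proposition 8(b) gives $a(p^\delta)=o(p^{(c+\varepsilon)\delta})$. So $a(p^\delta)\le p^{(c+\varepsilon)\delta}$ for all but finitely many prime powers. Multiplicativity gives $a(m)\ll m^{c+\varepsilon}$.

The lower bound is the construction of Brakenhoff and Isham. For $k\ge1$, every subgroup between $\mathbb Z+k^2\mathcal O$ and $\mathbb Z+k\mathcal O$ is a subring. The quotient of these two groups is $(\mathbb Z/k)^N$. The graphs of the homomorphisms $(\mathbb Z/k)^{N-d}\to(\mathbb Z/k)^d$ give $k^{d(N-d)}=k^{qc}$ subrings of index $k^{N+d}=k^q$.

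Letting $k$ run over the powers of $p$ shows that $\zeta_{\mathcal O,p}(c)$ diverges. Together with Proposition 8(b), this identifies the local abscissa. $\square$

### Proof of Theorem A

Write $\alpha=\alpha_n$ and $\sigma=\operatorname{Re}s$. Let $p$ lie outside a suitable finite set that contains the divisors of $\operatorname{disc}\mathcal O$.

*The noncritical terms.* There are finitely many noncritical cotypes with $1\le|\mathbf e|\le q$. By Theorem 7(c), each satisfies $\dim M_{\mathbf e}-\alpha|\mathbf e|<-1$.

By (11), the terms with $|\mathbf e|>q$ contribute $O(p^{(c-\sigma)(q+1)})$ in total, for $\sigma$ near or to the right of $\alpha$. Here $(\alpha-c)(q+1)\ge(q+1)/q>1$.

With Proposition 8(a), it follows that for all sufficiently small $\eta>0$,
$$\sum_{\mathbf e\ne0\text{ noncritical}}a_{\mathbf e}(p)\,p^{-\sigma|\mathbf e|}=O(p^{-1-\eta})\qquad(\sigma\ge\alpha-\eta).\tag{12}$$

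*The critical terms.* Subrings of cotype $\mathbf e^{(d)}$ correspond to subspaces of codimension $d$ in $(\mathbb Z+p\mathcal O)/(\mathbb Z+p^2\mathcal O)\cong\mathbb F_p^N$. Therefore
$$a_{\mathbf e^{(d)}}(p)=p^{qc}\big(1+O(1/p)\big).\tag{13}$$

Subrings of index $p$ correspond to subalgebras of codimension one in the étale algebra $\mathcal O/p\mathcal O$. Over $\overline{\mathbb F}_p$, such a subalgebra is obtained by equating two coordinates. Hence, as in [KMT], $a(p)$ is the number of two-element subsets of $\operatorname{Hom}(K,\overline{\mathbb Q})$ fixed by Frobenius.

Let $K_2$ be the étale algebra corresponding to the Galois set of these two-element subsets. It is a product of $r$ number fields. Its Dedekind zeta function $\zeta_{K_2}$ has $p$-th coefficient $a(p)$, and its only pole is at $s=1$, of order $r$.

*Factoring the zeta function.* Put
$$G(s)=\begin{cases}\zeta_{K_2}(s)& n\le5,\\ \zeta_{K_2}(s)\,\zeta(7s-6)& n=6,\\ \zeta(qs-qc)& n\ge7,\end{cases}
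\qquad H(s)=\frac{\zeta_{\mathcal O}(s)}{G(s)}=\sum_m b(m)m^{-s}.$$
The Euler factor of $G$ at $p$ cancels the main term of each critical cotype. The remaining terms are controlled by (12), by the error in (13), and by products of at least two terms of size $O(p^{-1+q\eta})$.

After decreasing $\eta$, the absolute values of the nonconstant terms in the Euler factor of $H$ at $p$ therefore sum to $O(p^{-1-\eta})$ for $\sigma\ge\alpha-\eta$. We may also assume $\eta<1/q$, so that $\alpha-\eta>c$. Then the Euler factors at the excluded primes converge absolutely in this half-plane, by Proposition 8(b).

Thus $H$ converges absolutely for $\sigma\ge\alpha-\eta$. Each of its Euler factors is positive at $\alpha$, so $H(\alpha)>0$.

*The case $n\le6$.* The series $\zeta_{\mathcal O}=GH$ has nonnegative coefficients and converges for $\sigma>1$. It continues holomorphically to $\sigma>1-\eta$, apart from a pole at $s=1$. The pole has order $r$ if $n\le5$, and order $r+1$ if $n=6$. Delange's Tauberian theorem [Dl] gives parts 1 and 2.

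*The case $n\ge7$.* Here $\alpha=\gamma$ and $G(s)=\sum_kk^{qc}(k^q)^{-s}$. Since $qc+1=q\gamma$ and $\eta<1/q$, we have
$$\sum_{k^q\le y}k^{qc}=\frac{y^\gamma}{q\gamma}+O(y^{\gamma-\eta})$$
uniformly for $y>0$. Therefore
$$A(X)=\sum_mb(m)\sum_{k^q\le X/m}k^{qc}=\frac{H(\gamma)}{q\gamma}X^\gamma+O\Big(X^{\gamma-\eta}\sum_m|b(m)|m^{-(\gamma-\eta)}\Big).$$
The last sum converges, and $H(\gamma)=\prod_p(1-p^{-1})\zeta_{\mathcal O,p}(\gamma)$. This proves part 3. $\square$
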